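# Brinkman's Law for Compressible Viscous Flows in Critically Perforated Planar Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homogenization limit of the time-dependent compressible Navier–Stokes equations in a planar domain with holes of critical size, at a fixed Mach number. For large data and on any time interval, finite energy weak solutions converge along a subsequence to a weak solution of the same system with a Brinkman friction term. The adiabatic exponent is any $\gamma>2$. The holes may have arbitrary shapes and need not be periodically arranged. The friction differs from that of the incompressible theory by the factor $(2\mu+\lambda)/(3\mu+\lambda)$, where $\mu,\lambda$ are the viscosity coefficients. The proof combines a cut-off of stream functions with a multiscale estimate of the pressure near each hole.

## 1. Introduction

Let $\Omega^\varepsilon$ be obtained from a bounded domain $\Omega\subset\mathbb R^2$ by removing holes of size $a$ at mutual distances at least of order $\varepsilon$. The density $\rho$ and the velocity $u$ of a viscous gas filling $\Omega^\varepsilon$ satisfy

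$$\partial_t\rho+\operatorname{div}(\rho u)=0\quad\text{in }(0,T)\times\Omega^\varepsilon,\tag{1.1}$$

$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u+\rho f\quad\text{in }(0,T)\times\Omega^\varepsilon,\tag{1.2}$$

$$u=0\quad\text{on }(0,T)\times\partial\Omega^\varepsilon.\tag{1.3}$$

Here $p=c_p\rho^\gamma$ with $c_p>0$, the force $f$ is bounded, $\mu>0$ and $\mu+\lambda\ge0$.

Our subject is the limit $\varepsilon\to0$ for the *critical* size $\log(\varepsilon/a)\sim\varepsilon^{-2}$, at which the total drag of the holes is of order one. For incompressible fluids, Allaire [1], following the scalar theory of Cioranescu and Murat [5], showed that the holes are then replaced by a Brinkman friction term.

For compressible fluids, the other regimes have been studied extensively. Large holes lead to Darcy's law [18, 10, 11, 9]. Subcritical holes leave no trace in the limit: see [7, 16, 21] in three dimensions and [19, 4] in two dimensions, where [19] treats $\gamma>2$. At the critical size, the closest results are those of Bella and Oschmann [3] and of Bella, Feireisl and Oschmann [2]. They let the Mach number vanish with $\varepsilon$ and recover the incompressible Brinkman system. To our knowledge, the critical limit at a fixed Mach number has not been identified in any dimension. The obstacle is that, near the holes, both $p$ and $\operatorname{div}u$ are multiplied by correctors that converge only weakly.

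We solve this problem in the plane for $\gamma>2$. The limit is again a Brinkman law, but Allaire's constant $4\pi\mu$ is replaced by

$$\Lambda=4\pi\mu\,\frac{2\mu+\lambda}{3\mu+\lambda}.\tag{1.4}$$

The starting point is a device from the analysis of Stokes flows in perforated domains by Jankowiak and Lozinski [13, Lemma 3.4 and proof of Theorem 3.1]. To enforce a boundary condition, one cuts off the stream function instead of the velocity, so that the correction is invisible to the pressure. Earlier forms of this device appear in [17, 12], and related test functions are used for subcritical holes in [4, 19]. We spread the cut-off over a prescribed range of logarithmic scales. This expresses the drag of a hole by a weighted average of the vorticity over any such range. As with the edge averages of [13], the relevant weights are of degree one. The new step is to combine these formulas with the transport of the density, and to show that the pressure does not contribute to the drag.

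The plan is the following. Section 2 gives the setting and the main theorem. Section 3 explains (1.4) formally and states the estimate that justifies it. Section 4 collects technical lemmas. The estimate is proved in Section 5, and the main theorem in Section 6.

## 2. Compressible flow in a critically perforated domain

We write $y^\perp=(-y_2,y_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\operatorname{curl}u=\partial_1u_2-\partial_2u_1$, and

$$\nu=2\mu+\lambda\ge\mu,\qquad\text{so that}\qquad\Lambda=\frac{4\pi\mu\nu}{\mu+\nu}.$$

The space $L^\alpha(0,T;L^\beta)$ is abbreviated $L^\alpha L^\beta$, and $C_wL^\beta$ denotes the weakly continuous functions on $[0,T]$ with values in $L^\beta$. Constants $C$ do not depend on $\varepsilon$, which tends to zero along a sequence and is always assumed small.

### 2.1. The perforated domain

**Assumption 2.1.** The domain $\Omega$ is bounded and Lipschitz, and $c_0\in(0,1)$ is fixed. For each $\varepsilon$, the discs $B(x_i,\varepsilon)$, $1\le i\le N$, are disjoint and contained in $\Omega$. We have $\Omega^\varepsilon=\Omega\setminus\bigcup_iH_i$, where the holes $H_i$ are compact and

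$$B(x_i,c_0a)\subset H_i\subset B(x_i,a).$$

Finally,

$$L:=\log\frac\varepsilon a\ge\frac{c_0}{\varepsilon^2},\qquad\frac1L\sum_i\delta_{x_i}\to\kappa\,dx\quad\text{weakly as measures.}$$

It follows that $N\le CL$ and that $\kappa$ is bounded. The critical case is $\kappa\not\equiv0$.

### 2.2. Weak solutions

Densities and velocities are extended by zero to $\mathbb R^2$. Set

$$\mathcal M(\varphi)=\iint\rho u\cdot\partial_t\varphi+\rho u\otimes u:\nabla\varphi+\rho f\cdot\varphi+(p-\nu\operatorname{div}u)\operatorname{div}\varphi-\mu\operatorname{curl}u\operatorname{curl}\varphi .$$

**Definition 2.2.** Let $G\subset\Omega$ be open and let $K\ge0$ be a bounded function. A *finite energy weak solution in $G$ with friction $K$* and data $(\rho_0,m_0)$ is a pair $(\rho,u)$ with the following properties.

1. We have $0\le\rho\in C_wL^\gamma(G)$, $u\in L^2H^1_0(G)$ and $\rho u\in C_wL^{2\gamma/(\gamma+1)}(G)$, with $\rho(0)=\rho_0$ and $(\rho u)(0)=m_0$. Equation (1.1) holds in $\mathcal D'((0,T)\times\mathbb R^2)$.
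2. $\mathcal M(\varphi)=\iint Ku\cdot\varphi$ for all $\varphi\in C_c^\infty((0,T)\times G)^2$.
3. For almost every $t$,

$$\int\Big(\frac{\rho|u|^2}2+\frac p{\gamma-1}\Big)(t)+\int_0^t\!\!\int\big(\mu|\operatorname{curl}u|^2+\nu|\operatorname{div}u|^2+K|u|^2\big)\le\int\Big(\frac{|m_0|^2}{2\rho_0}+\frac{p(\rho_0)}{\gamma-1}\Big)+\int_0^t\!\!\int\rho f\cdot u.$$

For $K=0$ and smooth domains, such solutions exist for all finite energy data [15, 8].

### 2.3. The limit problem

**Theorem 2.3.** *Let $\gamma>2$ and let Assumption 2.1 hold. Let $(\rho_\varepsilon,u_\varepsilon)$ be finite energy weak solutions in $\Omega^\varepsilon$ without friction, whose data satisfy*

$$\rho_{0,\varepsilon}\to\rho_0\ \text{ in }L^\gamma(\Omega),\qquad m_{0,\varepsilon}\rightharpoonup m_0\ \text{ in }L^1(\Omega),\qquad\int\frac{|m_{0,\varepsilon}|^2}{\rho_{0,\varepsilon}}\to\int\frac{|m_0|^2}{\rho_0}<\infty.$$

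*Then, along a subsequence,*

$$\rho_\varepsilon\to\rho\ \text{ in }C_wL^\gamma\text{ and in }L^1((0,T)\times\Omega),\qquad u_\varepsilon\rightharpoonup u\ \text{ in }L^2H^1_0(\Omega).$$

*The limit is a finite energy weak solution in $\Omega$ with friction $\Lambda\kappa$ and data $(\rho_0,m_0)$. In particular,*

$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)+4\pi\mu\,\frac{2\mu+\lambda}{3\mu+\lambda}\,\kappa\,u=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u+\rho f.$$

**Remark 2.4.** The constant $\Lambda$ does not depend on $c_p$, that is, on the Mach number. It is always smaller than the incompressible value $4\pi\mu$. It is exactly half of that value when the bulk viscosity $\mu+\lambda$ vanishes.

**Remark 2.5.** The proof uses the fact that, in the plane, the velocity rises from zero to its macroscopic value over many scales. It does not cover three dimensions, where this happens at the single scale $a$. Nor does it cover $\gamma\le2$.

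## 3. The flow around one hole

The index $\varepsilon$ is omitted in Sections 3–5. Near the hole $i$ we put $y=x-x_i$, and $B_r$ is the disc $|y|<r$. For $0\le\sigma\le L$, let $V_i(\sigma)$ be the mean of $u$ over the circle $|y|=ae^\sigma$. Introduce the weighted averages

$$D_i(\sigma)=\frac1{2\pi}\int_{a<|y|<ae^\sigma}\operatorname{div}u\,\frac y{|y|^2}\,dy,\qquad W_i(\sigma)=\frac1{2\pi}\int_{a<|y|<ae^\sigma}\operatorname{curl}u\,\frac{y^\perp}{|y|^2}\,dy.$$

All these vectors depend on time. In polar coordinates $(r,\theta)$ one has $y\operatorname{div}u+y^\perp\operatorname{curl}u=r\partial_ru-\partial_\theta u^\perp$. Hence

$$V_i(\sigma)-V_i(0)=D_i(\sigma)+W_i(\sigma).\tag{3.1}$$

### 3.1. A formal computation

Neglect inertia near a hole. Then $\nu\operatorname{div}u-p$ and $\mu\operatorname{curl}u$ are conjugate harmonic functions. If $4\pi F$ is the force on the hole, one expects for $a\ll|y|\ll\varepsilon$ that

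$$\nu\operatorname{div}u-p\approx\frac{2F\cdot y}{|y|^2},\qquad\mu\operatorname{curl}u\approx\frac{2F\cdot y^\perp}{|y|^2}.\tag{3.2}$$

Thus $\mu W_i(L)\approx LF$. In an incompressible fluid $D_i=0$, and (3.1) gives the force $4\pi\mu V_i(L)/L$. If instead the pressure is negligible in (3.2), then $\nu D_i(L)\approx LF$ as well, and the force is $\Lambda V_i(L)/L$.

The energy bound does not decide between these possibilities. The second one occurs because the velocity is almost uniform at each scale, so that the gas passes the hole before it can be strongly compressed.

### 3.2. A rigorous statement

For a family $X=(X_i(t))_{i\le N}$ put

$$[X]_1=\frac1L\sum_i\int|X_i|\,dt,\qquad[X]_2^2=\frac1L\sum_i\int|X_i|^2\,dt.$$

The families above are extended by zero outside $(0,T)$. For families supported in $(0,T+1)$ we have $[X]_1\le C[X]_2$. We write $X\rightharpoonup g$ if

$$\frac1L\sum_i\int X_i(t)\cdot\varphi(t,x_i)\,dt\to\iint g\cdot\varphi\qquad\text{for all }\varphi\in C_c^\infty((0,T)\times\Omega)^2.$$

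According to (3.2), the contribution of the pressure is measured by

$$Q_i(\sigma)=\nu D_i(\sigma)-\mu W_i(\sigma).$$

This definition can be rewritten as

$$(\mu+\nu)W_i=\nu(D_i+W_i)-Q_i.\tag{3.3}$$

**Theorem 3.1.** *Under the assumptions of Theorem 2.3, $Q(L)\rightharpoonup0$.*

## 4. Technical lemmas

### 4.1. Facts from the theory of compressible flows

Fix $q\in(2,\gamma)$ with conjugate exponent $q'$. Put $\delta=2/q'-1>0$ and $U(t)=1+\|\nabla u(t)\|_{L^2(\Omega)}$. The energy inequality, Gronwall's lemma and the Sobolev embedding of $H^1_0(\Omega)$ give

$$\|p\|_{L^\infty L^1}+\|\rho|u|^2\|_{L^\infty L^1}+\int_0^TU^2\le C,\qquad\|\rho u\|_{L^q}\le CU,\qquad\|\rho|u|^2\|_{L^q}\le CU^2.\tag{4.1}$$

**Lemma 4.1** ([6], [20, Chapter 6]). *Let $(\rho,u)$ satisfy item 1 of Definition 2.2, with $\gamma>2$. For every $g\in C^1([0,\infty))$ with bounded derivative,*

$$\partial_tg(\rho)+\operatorname{div}(g(\rho)u)+\big(\rho g'(\rho)-g(\rho)\big)\operatorname{div}u=0\quad\text{in }\mathcal D'((0,T)\times\mathbb R^2).\tag{4.2}$$

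*Moreover, $\int(\rho\log\rho)(t)=\int\rho_0\log\rho_0-\int_0^t\int\rho\operatorname{div}u$ for every $t$.*

Below, $\nabla\Delta^{-1}$ is the convolution with $x/(2\pi|x|^2)$, and $\mathcal R_{jl}=\partial_j\partial_l\Delta^{-1}$.

**Lemma 4.2** (commutator lemma, [15, 8]). *Let $v_n\rightharpoonup v$ in $L^{\alpha_1}(\mathbb R^2)$ and $w_n\rightharpoonup w$ in $L^{\alpha_2}(\mathbb R^2)$, where $\alpha_1,\alpha_2<\infty$ and $1/\alpha:=1/\alpha_1+1/\alpha_2<1$. Then*

$$v_n\mathcal R_{jl}w_n-w_n\mathcal R_{jl}v_n\rightharpoonup v\mathcal R_{jl}w-w\mathcal R_{jl}v\quad\text{in }L^\alpha(\mathbb R^2).$$

### 4.2. Lemmas on the holes

Let $e_i(t)=\|\nabla u(t)\|_{L^2(B(x_i,\varepsilon))}$. By (4.1), $[e]_2\le CL^{-1/2}$.

**Lemma 4.3.** *For $0\le\sigma'<\sigma''\le L$,*

$$|D_i(\sigma'')-D_i(\sigma')|^2\le\frac{\sigma''-\sigma'}{4\pi}\int_{ae^{\sigma'}<|y|<ae^{\sigma''}}|\operatorname{div}u|^2,\tag{4.3}$$

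*and the same holds for $W_i$ with $\operatorname{curl}u$ in place of $\operatorname{div}u$. In particular,*

$$[D(\sigma'')-D(\sigma')]_2+[W(\sigma'')-W(\sigma')]_2\le C\sqrt{(\sigma''-\sigma')/L}.\tag{4.4}$$

*Moreover, for $a\le r\le\varepsilon$,*

$$|V_i(0)|\le Ce_i,\qquad\|u\|_{L^2(B_r)}\le Cr\sqrt L\,e_i.\tag{4.5}$$

*Proof.* For a unit vector $c$, the integral of $(c\cdot y)^2|y|^{-4}$ over the annulus is $\pi(\sigma''-\sigma')$. The Cauchy–Schwarz inequality gives (4.3), and summation gives (4.4).

Since $u=0$ on $B_{c_0a}$, the scaled Poincaré and trace inequalities on $B_a$ give the bound on $V_i(0)$. By (3.1) and (4.3), $|V_i(\sigma)|\le C\sqrt L\,e_i$ for all $\sigma$. Finally, $u$ differs from its mean over $\partial B_r$ by at most $Cre_i$ in $L^2(B_r)$. ∎

Call a field $\varphi$ *admissible* if it is bounded, has compact support in $(0,T)\times\Omega$, and satisfies

$$\nabla\varphi\in L^\infty L^2,\qquad\partial_t\varphi\in L^2L^2,\qquad\operatorname{div}\varphi\in L^\infty L^\infty.$$

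By (4.1) and mollification, $\mathcal M(\varphi)=0$ for every admissible $\varphi$ that vanishes on all the discs $B(x_i,a)$. We fix a cut-off $\zeta\in C_c^\infty(B(0,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,1)$.

The next lemma replaces the holes by point forces.

**Lemma 4.4.** *Let $0\le\sigma'\le\sigma''-1$, $\bar r:=ae^{\sigma''}\le\varepsilon/4$ and $4a\le d\le\varepsilon$. Put*

$$F_i=\mu\,\frac{W_i(\sigma'')-W_i(\sigma')}{\sigma''-\sigma'}.\tag{4.6}$$

*If $\varphi$ is admissible, and is harmonic and divergence free in each $B(x_i,d)$, then*

$$\Big|\mathcal M(\varphi)-4\pi\sum_i\int_0^TF_i\cdot\varphi(t,x_i)\,dt\Big|\le CL\Big(\bar r^{\,\delta}+\frac{\bar r^{\,1+\delta}}d+\frac ad+\frac{\bar r}\varepsilon\Big)\int_0^T\big(U\|\partial_t\varphi\|_{L^2}+U^2\|\varphi\|_{L^\infty}\big)dt.$$

*Proof.* The constant field $c$ has the stream function $c\cdot y^\perp$. We cut it off by setting

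$$\eta(y)=\frac1{\sigma''-\sigma'}\int_{\sigma'}^{\sigma''}\min\Big(1,\frac{a^2e^{2\sigma}}{|y|^2}\Big)d\sigma,\qquad Sc=\nabla^\perp\big(\zeta(4y/\varepsilon)\,\eta\;c\cdot y^\perp\big).$$

The field $Sc$ is divergence free and equals $c$ on $B_a$. It satisfies $|S|+|y||\nabla S|\le C\min(1,\bar r^2/|y|^2)$. Hence $\|S\|_{L^{q'}}\le C\bar r^{\,1+\delta}$ and $\|\nabla S\|_{L^{q'}}\le C\bar r^{\,\delta}$.

The function $\min(1,r^2/|y|^2)\,c\cdot y^\perp$ is harmonic off the circle $|y|=r$. Its radial derivative jumps there by $-2c\cdot y^\perp/r$. Averaging in $\sigma$, we obtain

$$\operatorname{curl}Sc=-\frac2{\sigma''-\sigma'}\,\frac{c\cdot y^\perp}{|y|^2}\,\mathbf 1_{\{ae^{\sigma'}<|y|<\bar r\}}+O\big(|c|\,\bar r^2/\varepsilon^2\big)\quad\text{in }L^2.\tag{4.7}$$

Now take $c(t)=\varphi(t,x_i)$. Let $\Psi$ be the stream function of $\varphi-c$ in $B_d$ that vanishes at $y=0$, and put

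$$z_i=Sc+z_i',\qquad z_i'=\nabla^\perp\big(\zeta(y/a)\Psi\big).$$

Then $z_i$ is divergence free, is supported in $B_{\varepsilon/2}$, and equals $\varphi$ on $B_a$. Therefore $\mathcal M(\varphi)=\sum_i\mathcal M(z_i)$, and the pressure does not appear on the right.

Interior estimates for the harmonic fields $\varphi$ and $\partial_t\varphi$ give

$$\|z_i'\|_{H^1}\le C\frac ad\|\varphi\|_{L^\infty},\qquad|\partial_tc|+\|\partial_tz_i'\|_{L^\infty}\le\frac Cd\|\partial_t\varphi\|_{L^2}.$$

Consequently,

$$\|z_i\|_{W^{1,q'}}\le C\Big(\bar r^{\,\delta}+\frac ad\Big)\|\varphi\|_{L^\infty},\qquad\|\partial_tz_i\|_{L^{q'}}\le C\frac{\bar r^{\,1+\delta}}d\|\partial_t\varphi\|_{L^2}.$$

With (4.1), these bounds control the first three terms of $\mathcal M(z_i)$. By (4.7), the curl term equals $4\pi\int F_i\cdot c\,dt$ up to an error $C(a/d+\bar r/\varepsilon)\int U\|\varphi\|_{L^\infty}dt$. It remains to sum over the $N\le CL$ holes. ∎

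## 5. Proof of Theorem 3.1

We divide the scales into blocks. Put

$$A=\lfloor\exp L^{2/3}\rfloor,\qquad\ell=\log A,\qquad\sigma_n=n\ell,\qquad r_n=aA^n.$$

Any positive power of $A$ dominates all powers of $L$, and $e^{cL}$ dominates all powers of $A$ for any $c>0$.

Let $\Pi_n$ be the orthogonal projection of $L^2(\mathbb R)$ on the functions of time that are constant on each interval $(jr_n,(j+1)r_n)$, $j\in\mathbb Z$. These partitions are nested, because $A$ is an integer.

Fix $s\in(0,1/4)$. In this section $C$ and $c$ may depend on $s$, whereas $C_0$ does not. We consider the indices $n$ with $sL\le\sigma_n\le(1-s)L$. For these,

$$a/r_n\le e^{-sL},\qquad r_n\le r_n/\varepsilon\le e^{-sL}.\tag{5.1}$$

An interval $I$ of the partition defining $\Pi_{n+2}$ is called *good* if $I\subset(0,T)$ and $\langle U^2\rangle\le L$, where $\langle\cdot\rangle$ denotes the mean over $I$.

In the next two lemmas we fix a hole, an index $n$ and a good interval $I$. We drop the index $i$ and write

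$$r=r_n,\qquad\tau=|I|=A^2r,\qquad E=\langle e_i^2\rangle^{1/2}\le\sqrt L,$$

$$\mathcal A=\{r<|y|<Ar\},\qquad\mathcal A^+=\{r/A\le|y|\le A^3r\}.$$

All estimates are uniform in these choices.

### 5.1. The effective pressure near a hole

We first justify the first formula of (3.2).

**Lemma 5.1.** *Let $h,j_0,j_1$ have compact support in $I\times\mathcal A^+$ and satisfy*

$$|h|\le A/r,\qquad\partial_th=\operatorname{div}j_1+j_0,\qquad\|j_1(t)\|_{L^2}+r\|j_0(t)\|_{L^2}\le A^4U(t).\tag{5.2}$$

*Let $F$ be given by (4.6), with $\sigma''\le\sigma_{n+1}$. Then*

$$\Big|\Big\langle\int h\Big(p-\nu\operatorname{div}u+\frac{2F\cdot y}{|y|^2}\Big)dy\Big\rangle\Big|\le Ce^{-cL}.$$

*Proof.* Here $\lesssim$ denotes an inequality up to a fixed power of $A$. Let

$$\varphi=\zeta(y/r^{1/4})\,\nabla\Delta^{-1}h.$$

This field is supported in $B_\varepsilon$. It is harmonic and divergence free in $B_{r/A}$, and

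$$4\pi\varphi(t,x_i)=-2\int h\,\frac y{|y|^2}\,dy.$$

We have $|\nabla\Delta^{-1}h|\lesssim\min(1,r/|y|)$ and $\|h\|_{L^2}\lesssim1$. Hence

$$\|\varphi\|_{L^\infty}+\|\varphi\|_{H^1}\lesssim1,\qquad|\operatorname{div}\varphi-h|+|\operatorname{curl}\varphi|\lesssim r^{1/2}.$$

The $L^2$ norm of $\nabla\Delta^{-1}j_0$ on $B_{2A^3r}$ is $\lesssim r\|j_0\|_{L^2}$. Outside this disc, $|\nabla\Delta^{-1}j_0|\le C\|j_0\|_{L^1}/|y|$. Since $\log(1/r)\le CL$, it follows that $\|\partial_t\varphi\|_{L^2}\lesssim U$. Thus $\varphi$ is admissible. Hölder's inequality on its support gives

$$\|\varphi\|_{W^{1,q'}}\lesssim r^{\delta/4},\qquad\|\partial_t\varphi\|_{L^{q'}}\lesssim r^{\delta/4}U.$$

By (4.1), (5.1) and $\langle U^2\rangle\le L$, we conclude that

$$\tau^{-1}\mathcal M(\varphi)=\Big\langle\int h(p-\nu\operatorname{div}u)\Big\rangle+O(e^{-cL}).$$

On the other hand, Lemma 4.4 with $d=r/A$ and $\bar r\le Ar$ gives

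$$\tau^{-1}\mathcal M(\varphi)=4\pi\langle F\cdot\varphi(t,x_i)\rangle+O(e^{-cL}).$$

Comparing the two expressions proves the lemma. ∎

### 5.2. The estimate on one block of scales

The following lemma is the core of the proof. It matters that the constant $1/3$ in it is smaller than $1/2$.

**Lemma 5.2.** *We have*

$$\big|\langle Q(\sigma_{n+1})-Q(\sigma_n)\rangle\big|\le\frac1{3n}\big\langle|\Pi_{n-6}Q(\sigma_n)|^2\big\rangle^{1/2}+C\big(E+L^{-1/2}\big).$$

*Proof.* **Step 1: truncation of the pressure.** Let $k_1=1/(LAr)$ and $k_2=2L/r$. Define the increasing $C^1$ function

$$b(k)=\begin{cases}2k^2/k_1-k^3/k_1^2,&0\le k\le k_1,\\ k,&k_1\le k\le k_2,\\ 2k_2-k_2^2/k,&k\ge k_2,\end{cases}$$

and its convex primitive $\Phi(k)=\int_0^kb$. One checks that

$$b(k)\le\min(k,2k_2),\qquad kb'(k)\le2b(k),\qquad kb(k)\le3\Phi(k),\qquad\int_0^\infty\frac{b(k)}{k^2}\,dk=\log\frac{k_2}{k_1}+3.\tag{5.3}$$

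The last quantity is $\ell(1+o(1))$. Since $b^{-1}(k)\le\max(k,k_1)$ for $k\le k_2$, Young's inequality gives

$$pk\le\Phi(p)+\tfrac12k^2+\tfrac12k_1^2\qquad\text{for }p\ge0,\ 0\le k\le k_2.\tag{5.4}$$

From now on $b$ stands for $b(p(\rho))$. We also use

$$\beta=\frac1\gamma\int_0^p\Big(\frac pk\Big)^{1/\gamma}b(k)\,\frac{dk}k.$$

As functions of $\rho$, both $b$ and $\beta$ are $C^1$ with bounded derivative, and $\rho\,\partial_\rho\beta-\beta=b$. By (4.2),

$$\partial_t\beta+\operatorname{div}(\beta u)+b\operatorname{div}u=0,\qquad\partial_tb+\operatorname{div}(bu)+\hat b\operatorname{div}u=0,\qquad|\hat b|\le Cb.\tag{5.5}$$

Direct integration gives $\beta\le Cb$ for $p\le k_2$, and $\beta\le Ck_2(p/k_2)^{1/\gamma}$ for $p\ge k_2$. Therefore

$$b+\beta\le C\min\Big\{k_1^{-1/3}(pb)^{2/3},\ (pb)^{1/2},\ k_2^{1-2/\gamma}(pb)^{1/\gamma}\Big\}.\tag{5.6}$$

Indeed, the three expressions realize the minimum on the three ranges of $p$, in this order.

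**Step 2: a cut-off that moves with the flow.** The interval $[A^{1/8}\tau,A^{1/4}\tau]$ contains at least $c\ell$ radii $R$ for which the annuli $\mathcal O=\{R/2<|y|<3R\}$ are disjoint. We choose one with

$$\big\langle\|\nabla u\|_{L^2(\mathcal O)}^2\big\rangle\le CE^2/\ell.$$

Let $v(t)$ be the mean of $u$ over $\mathcal O$, and let $X(t)=\int_{\inf I}^tv$. By (4.5), $|X|\le CL\tau\le R/2$ on $I$.

Take $\vartheta\in C_c^\infty(I)$ with $0\le\vartheta\le1$ and $|\vartheta'|\le CL/\tau$, equal to $1$ on $I$ outside a set of measure $\tau/L$. Put

$$\chi=\vartheta(t)\,\zeta\Big(\frac{y-X(t)}R\Big)\Big(1-\zeta\Big(\frac{Ay}r\Big)\Big),\qquad h=\chi^3b,\qquad Y=\Big\langle\int hp\Big\rangle<\infty.$$

Then $\chi$ is supported in $I\times\mathcal A^+$ and equals $\vartheta$ on $\mathcal A$. Its material derivative $\dot\chi=\partial_t\chi+u\cdot\nabla\chi$ satisfies

$$|\dot\chi|\le C\Big(\frac L\tau\mathbf 1_{B_{3R}}+\frac{|u-v|}R\mathbf 1_{\mathcal O}+\frac Ar|u|\mathbf 1_{B_{2r/A}}\Big).\tag{5.7}$$

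We estimate $\mathcal T=\langle\int\chi^2|\dot\chi|(b+\beta)\rangle$ by pairing the three terms of (5.7) with the three bounds of (5.6), in order, and applying Hölder's inequality.

- For the first term, $L\tau^{-1}k_1^{-1/3}R^{2/3}\le L^{4/3}A^{-1/6}$.
- For the second, we use Poincaré's inequality on $\mathcal O$ and the choice of $R$.
- For the third, (4.5) gives $\|u\|_{L^{\gamma/(\gamma-1)}(B_{2r/A})}\le C(r/A)^{2-2/\gamma}\sqrt L\,e_i$.

The result is

$$\mathcal T\le C\Big(L^{4/3}A^{-1/6}\,Y^{2/3}+\ell^{-1/2}E\,Y^{1/2}+L\,(L/A)^{1-2/\gamma}\,Y^{1/\gamma}\Big).\tag{5.8}$$

**Step 3: two consequences of transport.** Testing the first equation of (5.5) with $\chi^3$ gives

$$\Big|\Big\langle\int h\operatorname{div}u\Big\rangle\Big|\le3\mathcal T.\tag{5.9}$$

Test the second equation with $\chi^3\log(|y|/r)$. The logarithm is bounded by $3\ell$ on $\mathcal A^+$, and $h^2\le hp$. Hence

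$$\Big|\Big\langle\int h\,\frac{u\cdot y}{|y|^2}\Big\rangle\Big|\le C\ell\big(\mathcal T+EY^{1/2}\big).$$

Poincaré's inequality on circles, (3.1) and Lemma 4.3 give

$$\int_{\mathcal A^+}\frac{|u-D(\sigma_n)-W(\sigma_n)|^2}{|y|^2}\,dy\le C\ell^2e_i^2.$$

Consequently,

$$\Big|\Big\langle\int h\,\frac{(D(\sigma_n)+W(\sigma_n))\cdot y}{|y|^2}\Big\rangle\Big|\le C\ell\big(\mathcal T+EY^{1/2}\big).\tag{5.10}$$

**Step 4: use of the momentum equation.** By (5.5), (5.7) and (4.5), the function $h$ satisfies (5.2) with

$$j_1=-hu,\qquad j_0=3\chi^2\dot\chi\,b-\chi^3\hat b\operatorname{div}u.$$

Apply Lemma 5.1 with $(\sigma',\sigma'')=(0,\sigma_n)$. By (3.3),

$$F=\frac{\mu}{(\mu+\nu)\sigma_n}\Big(\nu\big(D(\sigma_n)+W(\sigma_n)\big)-Q(\sigma_n)\Big).$$

Put $J(t)=2\int h\,y|y|^{-2}dy$. Using (5.9), (5.10) and $\ell/\sigma_n\le C\ell^{-1/2}$, we find

$$Y\le\frac\mu{(\mu+\nu)\sigma_n}\langle J\cdot Q(\sigma_n)\rangle+C\big(\mathcal T+\ell^{-1/2}EY^{1/2}+e^{-cL}\big).\tag{5.11}$$

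We next remove the fastest time oscillations of $Q(\sigma_n)$. By (5.2), $|J'|\le CA^5U/r$, while $|Q(\sigma_n)|\le C\sqrt L\,U$. Poincaré's inequality on intervals of length $r_{n-6}=A^{-6}r$ yields

$$\big|\langle J\cdot(Q(\sigma_n)-\Pi_{n-6}Q(\sigma_n))\rangle\big|=\big|\langle(J-\Pi_{n-6}J)\cdot Q(\sigma_n)\rangle\big|\le CL^{3/2}/A.$$

Define

$$g(t)=\frac{\mu}{(\mu+\nu)\sigma_n}\,\Pi_{n-6}Q(\sigma_n),\qquad G_\xi(y)=\Big(\frac{2\xi\cdot y}{|y|^2}\Big)_+\quad\text{for }\xi\in\mathbb R^2.$$

All powers of $Y$ in (5.8) are smaller than one, and $h\ge0$. Thus (5.11) and Young's inequality give

$$\Big\langle\int h\,(p-G_g)\Big\rangle\le\frac Y{12}+C\Big(\frac{E^2}\ell+\frac1{L^2}\Big).\tag{5.12}$$

**Step 5: an upper bound for the pressure.** Let $Z=\langle\int\chi^3\Phi(p)\rangle$. This quantity is finite, and $Y\le3Z$ by (5.3). By convexity,

$$\Phi(p)\le\Phi(G_g)+b\,(p-G_g).$$

The set $\{G_g>k\}$ is a disc of radius $|g|/k$. Therefore

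$$\int_{\mathbb R^2}\Phi(G_g)\,dy=\pi|g|^2\int_0^\infty\frac{b(k)}{k^2}\,dk=(1+o(1))\,\pi\ell|g|^2.$$

Together with (5.12), this gives

$$\tfrac34Z\le(1+o(1))\,\pi\ell\langle|g|^2\rangle+C\big(E^2/\ell+L^{-2}\big).$$

Hence, for a suitable constant $C$,

$$Z+\frac2{L^2}\le\pi\ell w^2,\qquad w:=\frac43\langle|g|^2\rangle^{1/2}+C\Big(\frac E\ell+\frac1{L\sqrt\ell}\Big).\tag{5.13}$$

Note that $w\le L$, because $\langle|g|^2\rangle\le CE^2/L\le C$.

**Step 6: conclusion.** Consider the vector

$$P=\frac1{2\pi}\Big\langle\vartheta^3\int_{\mathcal A}p\,\frac y{|y|^2}\,dy\Big\rangle.$$

Let $|\xi|=w$. Then $G_\xi\le k_2$ on $\mathcal A$, and $\frac12\int_{\mathcal A}G_\xi^2=\pi\ell w^2$. Since $p\ge0$, inequalities (5.4) and (5.13) give

$$4\pi\,\xi\cdot P\le\Big\langle\vartheta^3\int_{\mathcal A}p\,G_\xi\Big\rangle\le Z+\pi\ell w^2+\frac2{L^2}\le2\pi\ell w^2.$$

Thus $|P|\le\ell w/2$.

Now apply Lemma 5.1 with $(\sigma',\sigma'')=(\sigma_n,\sigma_{n+1})$ to the two components of $\vartheta^3\mathbf 1_{\mathcal A}\,y/(2\pi|y|^2)$. They satisfy (5.2) with $j_1=0$. The term containing $F$ equals $\langle\vartheta^3\ell F\rangle=\mu\langle\vartheta^3(W(\sigma_{n+1})-W(\sigma_n))\rangle$. We obtain

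$$P=\big\langle\vartheta^3\big(Q(\sigma_{n+1})-Q(\sigma_n)\big)\big\rangle+O(e^{-cL}).$$

By (4.3), removing $\vartheta^3$ changes the right side by at most $C(\ell/L)^{1/2}E$. Finally, $\nu\ge\mu$ implies $\ell|g|\le|\Pi_{n-6}Q(\sigma_n)|/(2n)$. The bound $|P|\le\ell w/2$ now gives the lemma. ∎

### 5.3. Summation over the scales

Let $n_0$ and $n_1$ be the smallest and largest indices with $sL\le\sigma_n\le(1-s)L$. Write $Q_n$ for the family $Q(\sigma_n)$, and put

$$q_n=[\Pi_{n+1}Q_n]_1,\qquad d_n=[(\Pi_{n-6}-\Pi_{n+2})Q_n]_2.$$

We first bound the $d_n$. The annuli of different blocks are disjoint, so (4.3) gives $\sum_n[Q_{n+1}-Q_n]_2^2\le C\ell/L$. There are at most $L/\ell$ blocks, whence $\sum_n[Q_{n+1}-Q_n]_2\le C$. Since the projections are nested and $[Q_n]_2\le C$,

$$d_n^2=[\Pi_{n-6}Q_n]_2^2-[\Pi_{n+2}Q_n]_2^2\le[\Pi_{n-6}Q_n]_2^2-[\Pi_{n+2}Q_{n+8}]_2^2+C[Q_{n+8}-Q_n]_2.$$

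The first two terms on the right telescope with step 8. Hence

$$\sum_{n=n_0}^{n_1}d_n^2\le C,\qquad\sum_{n=n_0}^{n_1}\frac{d_n}n\le Cn_0^{-1/2}\to0.\tag{5.14}$$

Multiply the inequality of Lemma 5.2 by $|I|/L$, and sum over the holes and the good intervals. The terms $E$ contribute at most $C[e]_2\le CL^{-1/2}$. The terms $\langle|\Pi_{n-6}Q_n|^2\rangle^{1/2}$ add up to at most $[\Pi_{n+2}Q_n]_1+Cd_n$.

The remaining intervals that meet $(0,T)$ have total length at most $C/L$. By the Cauchy–Schwarz inequality, they contribute at most $CL^{-1/2}$ to $[\Pi_{n+2}(Q_{n+1}-Q_n)]_1$. Since $[\Pi_{n+2}Q_n]_1\le q_n$, we arrive at

$$q_{n+1}\le\Big(1+\frac1{3n}\Big)q_n+C\frac{d_n}n+CL^{-1/2},\qquad n_0\le n<n_1.$$

The product of the factors $1+1/(3n)$ is at most $C_0s^{-1/3}$. There are $O(L^{1/3})$ steps, and $q_{n_0}\le C_0s^{1/2}$ by (4.4). With (5.14), this gives

$$\limsup_{\varepsilon\to0}q_{n_1}\le C_0s^{1/6}.$$

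Moreover, $[Q(L)-Q_{n_1}]_1\le C_0s^{1/2}$ by (4.4), and $Q_{n_1}-\Pi_{n_1+1}Q_{n_1}\rightharpoonup0$ because $r_{n_1+1}\to0$. Thus, for every test field $\varphi$,

$$\limsup_{\varepsilon\to0}\Big|\frac1L\sum_i\int Q_i(L)\cdot\varphi(t,x_i)\,dt\Big|\le C_0s^{1/6}\|\varphi\|_{L^\infty}.$$

Letting $s\to0$ proves Theorem 3.1. ∎

## 6. Proof of Theorem 2.3

We restore the index $\varepsilon$ and extract subsequences without comment. By (4.1) and (1.1), $u_\varepsilon\rightharpoonup u$ in $L^2H^1_0$ and $\rho_\varepsilon\to\rho$ in $C_wL^\gamma$. For $\alpha>1$, the embedding $L^\alpha(\Omega)\subset H^{-1}(\Omega)$ is compact. Therefore $\rho_\varepsilon u_\varepsilon\rightharpoonup\rho u$, and (1.1) holds in the limit.

Step 1 below identifies the friction. Steps 2–4 then adapt the compactness method of [15, 8], with Lemma 4.4 in place of the momentum equation.

For a smooth compactly supported function or field $\phi$, and for $d\le\varepsilon/2$, put

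$$\phi^{[d]}(t,x)=\phi(t,x)+\sum_i\zeta\Big(\frac{x-x_i}d\Big)\big(\phi(t,x_i)-\phi(t,x)\big).$$

This function equals $\phi(t,x_i)$ on $B(x_i,d)$, and $\phi$ outside the discs $B(x_i,2d)$. It is bounded in $W^{1,\infty}$ uniformly in $\varepsilon$ and $d$.

**Step 1: the friction force.** The mean of $u_\varepsilon$ over $B(x_i,\varepsilon)$ differs from $V_i(L)$ by at most $Ce_i$. The functions $(\pi\varepsilon^2L)^{-1}\sum_i\mathbf 1_{B(x_i,\varepsilon)}$ are independent of time and converge weakly-$*$ to $\kappa$ in $L^\infty$. For smooth $\varphi$, the function $\int_0^Tu_\varepsilon\cdot\varphi\,dt$ converges weakly in $H^1$, hence strongly in $L^2$. It follows that $V(L)\rightharpoonup\kappa u$. By (3.1) and (4.5),

$$D(L)+W(L)\rightharpoonup\kappa u.\tag{6.1}$$

For $1/2\le s\le1$, let $F_i^s=\mu W_i(sL)/(sL)$. Theorem 3.1, (3.3) and (6.1) give $4\pi LF^1\rightharpoonup\Lambda\kappa u$. By (4.4), $[LF^s-LF^1]_1\le C\sqrt{1-s}$.

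For fixed $s<1$, apply Lemma 4.4 twice to the field $\varphi^{[d]}$ with $d=ae^{sL}$: once with $(\sigma',\sigma'')=(0,sL)$, and once with $(0,L/2)$. Both errors tend to zero, so $L(F^s-F^{1/2})\rightharpoonup0$. Letting $s\to1$, we obtain

$$4\pi LF^{1/2}\rightharpoonup\Lambda\kappa u,\qquad\sum_i|F_i^{1/2}(t)|\le CU(t).\tag{6.2}$$

The second statement follows from (4.3).

From now on $d=ae^{L/2}$. Let $\varphi_\varepsilon$ be admissible fields that are harmonic and divergence free in each $B(x_i,d)$. Assume that $\varphi_\varepsilon$ is bounded in $L^\infty$ and that $\partial_t\varphi_\varepsilon$ is bounded in $L^2L^2$. Lemma 4.4 gives

$$\mathcal M_\varepsilon(\varphi_\varepsilon)=4\pi\sum_i\int_0^TF_i^{1/2}\cdot\varphi_\varepsilon(t,x_i)\,dt+o(1).\tag{6.3}$$

By (6.2), the right side is bounded. It tends to $\iint\Lambda\kappa u\cdot\varphi$ if $\varphi_\varepsilon$ converges uniformly to a continuous, compactly supported field $\varphi$.

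**Step 2: integrability of the pressure.** Let

$$\omega_\varepsilon=1-\sum_i\zeta\Big(\frac{x-x_i}d\Big),\qquad T_k(\rho)=\frac{\rho}{1+\rho/k},\qquad h_\varepsilon=\omega_\varepsilon T_k(\rho_\varepsilon),\qquad\psi_\varepsilon=\nabla\Delta^{-1}h_\varepsilon.$$

Then $\omega_\varepsilon\to1$ in $W^{1,\alpha}(\Omega)$ for all $\alpha<2$. By (4.2),

$$\partial_th_\varepsilon+\operatorname{div}(h_\varepsilon u_\varepsilon)=j_\varepsilon,\qquad|j_\varepsilon|\le T_k(\rho_\varepsilon)\big(|u_\varepsilon||\nabla\omega_\varepsilon|+|\operatorname{div}u_\varepsilon|\big).\tag{6.4}$$

Since $T_k(\rho)\le\rho$ and $\gamma>2$, (4.1) bounds $j_\varepsilon$ in $L^2L^\alpha$ for some $\alpha>1$, and $h_\varepsilon u_\varepsilon$ in $L^2L^q$. These bounds are uniform in $k$ and $\varepsilon$. Thus $\psi_\varepsilon$ is bounded in $L^\infty W^{1,\gamma}(\Omega)$, and $\partial_t\psi_\varepsilon$ is bounded in $L^2L^2(\Omega)$.

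Let $0\le\phi\in C_c^\infty((0,T)\times\Omega)$ and $\phi_\varepsilon=\phi^{[2d]}$. Formula (6.3) applies to $\phi_\varepsilon\psi_\varepsilon$. By (4.1), every term in it other than $\iint\phi_\varepsilon p_\varepsilon h_\varepsilon$ is bounded, uniformly in $k$ and $\varepsilon$. So this term is bounded too.

Letting $k\to\infty$, we see that $\omega_\varepsilon\rho_\varepsilon^{\gamma+1}$ is bounded in $L^1_{\rm loc}$. Hence

$$\omega_\varepsilon p_\varepsilon\rightharpoonup\bar p\quad\text{in }L^{1+1/\gamma}_{\rm loc}((0,T)\times\Omega).\tag{6.5}$$

**Step 3: the momentum equation.** Let $\varphi\in C_c^\infty(\Omega)^2$. Subtract from $\varphi^{[2d]}$ the fields $S\varphi(x_i)$ constructed in Lemma 4.4, with $(\sigma',\sigma'')=(0,L/2)$. The resulting field $\tilde\varphi_\varepsilon$ vanishes near the holes and tends to $\varphi$ in $L^\alpha$ for all $\alpha<\infty$. The estimates in the proof of that lemma, with (4.1) and (6.2), give

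$$\Big|\frac d{dt}\int\rho_\varepsilon u_\varepsilon\cdot\tilde\varphi_\varepsilon\Big|\le CU+o(1)\,U^2.$$

By the Arzelà–Ascoli argument, $\rho_\varepsilon u_\varepsilon\to\rho u$ in $C_wL^{2\gamma/(\gamma+1)}$. In particular, the limit has the initial momentum $m_0$. The convergence is strong in $C([0,T];H^{-1})$, so

$$\rho_\varepsilon u_\varepsilon\otimes u_\varepsilon\rightharpoonup\rho u\otimes u\quad\text{in }L^2L^{4/3}.$$

Now apply (6.3) to $\varphi^{[2d]}$, with $\varphi\in C_c^\infty((0,T)\times\Omega)^2$. Its first derivatives converge to those of $\varphi$ in $L^\alpha$ for all $\alpha<\infty$. Its divergence vanishes wherever $\omega_\varepsilon\ne1$, so (6.5) applies to the pressure term. We obtain

$$\overline{\mathcal M}(\varphi)=\iint\Lambda\kappa\,u\cdot\varphi,\tag{6.6}$$

where $\overline{\mathcal M}$ is formed with $\rho$, $u$ and the pressure $\bar p$. By mollification, (6.6) holds for all admissible $\varphi$.

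**Step 4: strong convergence of the density.** Fix $k$. By (6.4), $h_\varepsilon\to h$ in $C_wL^\alpha$ for all $\alpha<\infty$, and $j_\varepsilon\rightharpoonup j$ in $L^2L^{3/2}$. The limits satisfy $\partial_th+\operatorname{div}(hu)=j$. Moreover, $\psi_\varepsilon\to\psi=\nabla\Delta^{-1}h$ uniformly on $[0,T]\times\overline\Omega$. By (6.3) and (6.6),

$$\mathcal M_\varepsilon(\phi_\varepsilon\psi_\varepsilon)\to\overline{\mathcal M}(\phi\psi).\tag{6.7}$$

We expand both sides. The force term and the terms containing a derivative of $\phi_\varepsilon$ converge to their counterparts. Put $v_\varepsilon=\phi_\varepsilon\rho_\varepsilon u_\varepsilon$. The remaining inertial terms are

$$-\iint j_\varepsilon\operatorname{div}\Delta^{-1}v_\varepsilon+\sum_{l,m}\iint u_{\varepsilon,m}\big(v_{\varepsilon,l}\mathcal R_{lm}h_\varepsilon-h_\varepsilon\mathcal R_{lm}v_{\varepsilon,l}\big).$$

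Since $2\gamma/(\gamma+1)>4/3$, the function $\operatorname{div}\Delta^{-1}v_\varepsilon$ converges strongly in $L^2L^4(\Omega)$. By Lemma 4.2, the bracket converges weakly in $L^{4/3}$ at each time, with a uniform bound. It therefore converges strongly in $L^2H^{-1}(\Omega)$. So these terms also converge to their counterparts.

What remains of (6.7) is the effective viscous flux identity

$$\iint\phi_\varepsilon\,(p_\varepsilon-\nu\operatorname{div}u_\varepsilon)\,h_\varepsilon\to\iint\phi\,(\bar p-\nu\operatorname{div}u)\,h.\tag{6.8}$$

By concavity, $h\le T_k(\rho)$, so $z=T_k^{-1}(h)$ is well defined and $z\le\rho$. Passing to the limit in

$$\iint\phi_\varepsilon\,\omega_\varepsilon\big(p_\varepsilon-p(z)\big)\big(T_k(\rho_\varepsilon)-h\big)\ge0$$

gives $\lim\iint\phi_\varepsilon p_\varepsilon h_\varepsilon\ge\iint\phi\,\bar p\,h$. By (6.8), the weak limit of $h_\varepsilon\operatorname{div}u_\varepsilon$ is at least $h\operatorname{div}u$.

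Since $\gamma>2$, the quantity $\limsup_\varepsilon\|h_\varepsilon-\rho_\varepsilon\|_{L^2L^2}$ tends to zero as $k\to\infty$. Hence the weak limit of $\rho_\varepsilon\operatorname{div}u_\varepsilon$ in $L^2L^{2\gamma/(\gamma+2)}$ is at least $\rho\operatorname{div}u$. Lemma 4.1, applied to $\rho_\varepsilon$ and to $\rho$, now gives

$$\limsup_{\varepsilon\to0}\int(\rho_\varepsilon\log\rho_\varepsilon)(t)\le\int(\rho\log\rho)(t)\qquad\text{for every }t.$$

By strict convexity, $\rho_\varepsilon(t)\to\rho(t)$ in $L^1(\Omega)$. Thus $\rho_\varepsilon\to\rho$ in $L^1((0,T)\times\Omega)$, and $\bar p=p(\rho)$.

**Step 5: the energy inequality.** Let $\sigma=L-\sqrt L$, and let $O_\varepsilon$ be the union of the discs $B(x_i,ae^\sigma)$. Its measure tends to zero. Therefore $\mathbf 1_{\Omega\setminus O_\varepsilon}\nabla u_\varepsilon\rightharpoonup\nabla u$, and the lower limit of the viscous dissipation outside $O_\varepsilon$ is at least the viscous dissipation of $u$.

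Inside $O_\varepsilon$, (4.3) and the Cauchy–Schwarz inequality give

$$\int_{O_\varepsilon}\big(\mu|\operatorname{curl}u_\varepsilon|^2+\nu|\operatorname{div}u_\varepsilon|^2\big)\ge\frac{4\pi}L\sum_i\big(\mu|W_i(\sigma)|^2+\nu|D_i(\sigma)|^2\big)\ge\frac\Lambda L\sum_i|X_i|^2,$$

where $X=D(\sigma)+W(\sigma)$. By (4.4) and (6.1), $X\rightharpoonup\kappa u$. For $\varphi\in C_c^\infty((0,t)\times\Omega)^2$, use

$$|X_i|^2\ge2X_i\cdot\varphi(\cdot,x_i)-|\varphi(\cdot,x_i)|^2.$$

Let $\varepsilon\to0$, and then let $\varphi\to u$ in $L^2$. The lower limit of the dissipation in $(0,t)\times O_\varepsilon$ is then seen to be at least $\int_0^t\int\Lambda\kappa|u|^2$.

The energy at time $t$ is convex and weakly lower semicontinuous in $(\rho,\rho u)$. The initial energy and the work of $f$ converge. This proves item 3 of Definition 2.2 with $K=\Lambda\kappa$, and completes the proof of Theorem 2.3. ∎
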